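\documentclass[a4paper,11pt]{amsart}
\usepackage[centering]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\hh}{\mathfrak h}
\newcommand{\LL}{\mathcal L}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\Ent}{Ent}
\newcommand{\sq}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\title[Gaussian fluctuations of Alternating Sign Matrices]{On the Bulk Refined Enumeration and the Gaussian Fluctuations of Alternating Sign Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count Alternating Sign Matrices according to the sum of their entries in a corner rectangle. We prove that the generating polynomial has no zero in the open right half-plane, and deduce that this sum satisfies central and local limit theorems at almost every position where a large random matrix is not frozen.
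\end{abstract}

\maketitle
{\footnotesize\tableofcontents}

\section{Introduction}
The classical refined enumerations of Alternating Sign Matrices (ASMs) record what happens on the boundary of the matrix: in the first row for Zeilberger \cite{Zeil}, in the first and last rows for Fonseca and Zinn-Justin \cite{FZJ}. This work is about the interior. The natural statistic there is the sum of the entries in a corner rectangle, which is the height function of the 6-Vertex model with Domain Wall Boundary Conditions. Its fluctuations are expected to be Gaussian wherever the matrix is not frozen. The difficulty is that the uniform measure on ASMs is not free fermionic, and no determinantal formula is known for the law of the height in the bulk.

Much is now known about large ASMs near the frozen region. The arctic curve predicted by Colomo and Pronko \cite{CP} was established by Aggarwal \cite{Agg}. Fluctuations near the sides of the matrix were found by Gorin \cite{Gorin}, and those of the frozen boundary by Ayyer, Chhita and Johansson \cite{ACJ}, Li \cite{Li} and Liao \cite{Liao}. In the bulk, Bufetov and Obukhov \cite{BO} have recently determined the limit shape, which is a law of large numbers. Gaussian fluctuations of the height are known for dimer models \cite{Ken} and for their small perturbations in translation-invariant states \cite{GMT}. Further from free fermions, the results concern zero slope: logarithmic variance for square ice \cite{DHLRR}, and convergence to the Gaussian free field in a range of weights \cite{DKLM}. The height function of an ASM has a slope that varies from point to point, and to our knowledge no limit law has been obtained for it in the bulk.

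We prove such a law. The main step is an exact statement of Lee--Yang type, valid in every size, at every position and for arbitrary boundary conditions: \emph{the generating polynomial of the height has no zero with positive real part}. The height is therefore distributed as a sum of independent variables with values in $\{0,1,2\}$, and is close to Gaussian as soon as its variance is large. We then show that almost every position of a large ASM either is frozen or has a large variance. We do not determine the order of the variance, which should be $\log n$, nor do we remove the exceptional positions. Convergence of the whole field remains open.

Several ingredients are borrowed. Conditioning two independent surfaces on their sum goes back to Sheffield's cluster swapping \cite{Sh} and is used by Lammers and Ott \cite{LO}. That a 6-Vertex height function with \emph{flat} boundary condition is built from independent signs is a feature of the work of Glazman and Lammers \cite{GL}; Lemma~\ref{signs} is a version of this for arbitrary planar graphs. Our observation is that together these locate the complex zeros for \emph{any} boundary condition. For the passage from zeros to limit theorems, see \cite{LPRS,MS}. The divergence of the variance rests on Sheffield's theory of translation-invariant states.

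Section 2 sets up the models and lists the results that we quote. The theorems are stated in section 3 and proved in section 4, by means of three lemmas whose proofs form the appendices.

\section{The models}

\subsection{Alternating Sign Matrices}
An ASM of size $n$ is an $n\times n$ matrix $M$ with entries in $\{0,\pm1\}$ whose nonzero entries alternate in sign and sum to $1$ in each row and each column. Their number is $A_n=\prod_{j=0}^{n-1}(3j+1)!/(n+j)!$. Extend $M$ by zeros and put
\[
H(i,j)=\sum_{i'\le i,\ j'\le j}M_{i'j'},\qquad (i,j)\in\Z^2 .
\]
Then
\begin{equation}\label{incr}
H(i+1,j)-H(i,j)\in\{0,1\},\qquad H(i,j+1)-H(i,j)\in\{0,1\}.
\end{equation}
We call \emph{height function} any $H:\Z^2\to\Z$ satisfying \eqref{incr}, and the differences in \eqref{incr} its \emph{increments}. The ASMs of size $n$ correspond bijectively to the height functions which agree, outside $\{1,\dots,n-1\}^2$, with that of the identity matrix.

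\subsection{6-Vertex model}\label{6V}
Up to an additive constant, a height function shows one of six patterns on the corners of a unit square. We give them positive weights
\[
a:\ \sq0000,\ \sq0112,\qquad b:\ \sq0101,\ \sq0011,\qquad c:\ \sq0001,\ \sq0111,
\]
which may depend on the square. The last two patterns are the entries $1$ and $-1$ of an ASM.

Let $\Lambda\subset\Z^2$ be a finite set whose complement is connected, and let $H_0$ be a height function. The \emph{6-Vertex model on $\Lambda$ with boundary condition $H_0$} is the probability measure on the height functions equal to $H_0$ outside $\Lambda$ which is proportional to the product of the weights of the unit squares meeting $\Lambda$. The uniform measure on ASMs is an instance with $a=b=c$.

\subsection{Translation-invariant states and the limit shape}\label{quoted}
In this subsection $a=b=c$. Let $\Omega$ be the compact space of height functions modulo additive constants. A \emph{state} is a translation-invariant probability measure $\nu$ on $\Omega$. Its \emph{slope} $S(\nu)\in[0,1]^2$ is the pair of mean increments. Write $\Ent_m(\nu)$ for the Shannon entropy of the increments \eqref{incr} with $0\le i,j<m$, and set
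\[
\ent(\nu)=\lim_{m\to\infty}m^{-2}\Ent_m(\nu),\qquad s(u)=\max\{\ent(\nu):S(\nu)=u\}.
\]
The function $s$ is concave on $[0,1]^2$ and vanishes on the boundary.

Let $\Lambda_R=\{-R,\dots,R\}^2$. To \emph{resample} $H$ in $\Lambda_R$ is to replace it with a uniformly chosen height function which agrees with it outside $\Lambda_R$. A measure on height functions, or on $\Omega$, is \emph{Gibbs} if it is invariant under all resamplings. A Gibbs state is \emph{rough} if it is not the image in $\Omega$ of any Gibbs probability measure on height functions.

We use the following known results.
\begin{itemize}
\item[(F1)] \emph{The function $s$ is strictly concave on $(0,1)^2$} \cite[Chapter 8]{Sh}.
\item[(F2)] \emph{There is a Lipschitz function $\hh$ on $[0,1]^2$ such that, for a uniform ASM of size $n$, $\sup_\xi|n^{-1}H(\lfloor n\xi\rfloor)-\hh(\xi)|\to0$ in probability, and}
\[
\lim_{n\to\infty}n^{-2}\log A_n=\int_{[0,1]^2}s(\nabla\hh(\xi))\,d\xi .
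\]
This is the variational principle, see \cite[Chapter 7]{Sh} and \cite{LT}. The function $\hh$ is the limit shape of \cite{BO}; we shall not need a formula for it.
\item[(F3)] \emph{For each $u\in(0,1)^2$ there is exactly one ergodic state $\nu_u$ of slope $u$ and entropy $s(u)$. It is Gibbs, tail trivial and rough} \cite[Chapters 6, 8 and 9]{Sh}.
\end{itemize}
The results of \cite{Sh} hold for convex nearest-neighbour potentials; ours is $0$ on $\{0,1\}$ and $+\infty$ elsewhere. Roughness appears there in the form that, in two dimensions, a state as in (F3) which is not rough has its slope in the dual of the lattice of translations. Here this dual lattice is $\Z^2$, which does not meet $(0,1)^2$.

The \emph{liquid region} is, as usual,
\[
\LL=\{\xi\in(0,1)^2:\ \nabla\hh(\xi)\text{ exists and lies in }(0,1)^2\}.
\]
It covers more than $60\%$ of the square. Indeed the limit in (F2) equals $\log(3\sqrt3/4)>0.2616$, while $s$ is at most Lieb's constant $\frac32\log\frac43<0.4316$ \cite{Lieb}.

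\section{The theorems}

\subsection{ASM generating function}
For a position $x=(i,j)$, let $A_{n,k}(x)$ be the number of ASMs of size $n$ with $H(x)=k$, and let
\[
A_n(x;w)=\sum_kA_{n,k}(x)\,w^k .
\]
For $i=1$ these polynomials encode the position of the $1$ in the first row, and for $i=n-1$ that of the $1$ in the last row. For example,
\[
A_3((1,1);w)=5+2w,\qquad A_4((2,2);w)=4+34w+4w^2 .
\]
We write $\mu_n(x)$ and $\sigma_n(x)$ for the mean and the standard deviation of $H(x)$ in a uniform ASM of size $n$.

\subsection{The half-plane theorem}
\begin{theorem}\label{half}
Consider the 6-Vertex model of section~\ref{6V}, with any boundary condition and with $c\ge\max(a,b)$ on every unit square. Let $x,y\in\Z^2$.
\begin{itemize}
\item[(i)] $\E\,w^{H(x)-H(y)}\ne0$ whenever $\operatorname{Re}w>0$. In particular, $A_n(x;w)$ has no zero with positive real part.
\item[(ii)] Up to an additive constant, $H(x)-H(y)$ is distributed as a sum of independent variables with values in $\{0,1,2\}$. If its mean is $\mu$ and its standard deviation is $\sigma>0$, then
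\[
\sup_{v\in\mathbb R}\left|\PP\left(\frac{H(x)-H(y)-\mu}{\sigma}\le v\right)-\int_{-\infty}^v\frac{e^{-z^2/2}}{\sqrt{2\pi}}\,dz\right|\le\frac2\sigma .
\]
\item[(iii)] Let $X=\sum_pt_pH(p)$ be a finite real linear combination of heights, and $\|t\|=\sum_p|t_p|$. Its cumulants satisfy
\[
|\kappa_m(X)|\le m!\,\|t\|^{m-2}\Var X,\qquad m\ge2 .
\]
\end{itemize}
\end{theorem}

Besides the uniform measure, this covers the enumeration of ASMs with any weight at least $1$ per entry $-1$.

\subsection{The limit theorem}
\begin{theorem}\label{main}
Let $H$ be the height function of a uniform ASM of size $n$. There are measurable sets $\LL_n\subset\LL$, with the area of $\LL\setminus\LL_n$ tending to $0$, for which the following holds as $n\to\infty$.
\begin{itemize}
\item[(i)] Uniformly in $x=\lfloor n\xi\rfloor$ with $\xi\in\LL_n$, we have $\sigma_n(x)\to\infty$, and $(H(x)-\mu_n(x))/\sigma_n(x)$ converges in law to a standard Gaussian variable.
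\item[(ii)] Uniformly in the same $x$ and in $k\in\Z$,
\[
A_{n,k}(x)=\frac{A_n}{\sqrt{2\pi}\,\sigma_n(x)}\left(\exp\left(-\frac{(k-\mu_n(x))^2}{2\sigma_n(x)^2}\right)+o(1)\right).
\]
\item[(iii)] For any fixed number of such positions, which may depend on $n$, every subsequential limit of the vector of normalized heights is jointly Gaussian.
\end{itemize}
Outside $\LL$ the matrix is frozen: for every $R$,
\begin{equation}\label{frozen}
\int_{[0,1]^2\setminus\LL}\PP\bigl(H\text{ is not affine on }\lfloor n\xi\rfloor+\Lambda_R\bigr)\,d\xi\longrightarrow0 .
\end{equation}
\end{theorem}

In infinite volume there is no exceptional set, and we obtain a central limit theorem for square ice at every slope.

\begin{cor*}
Let $u\in(0,1)^2$. Under $\nu_u$, the variable $H(y)-H(0)-u\cdot y$, divided by its standard deviation, converges in law to a standard Gaussian variable as $|y|\to\infty$.
\end{cor*}

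\section{The proof}

\subsection{Labellings of planar diagrams}\label{diagrams}
A \emph{diagram} $\Gamma$ is a finite disjoint union, drawn on the sphere, of simple closed curves and of connected $4$-regular plane graphs. Loops and multiple edges are allowed. The \emph{faces} of $\Gamma$ are the components of its complement, and one of them is chosen as the \emph{root}. A \emph{labelling} is an integer function $d$ on the faces which vanishes on the root and changes by $\pm1$ across each edge and each curve.

The four corners at a vertex form two opposite pairs, and a labelling is constant on at least one of the pairs. Give the vertex a weight $\alpha$ if $d$ is not constant on the first pair, $\beta$ if it is not constant on the second, and $\gamma$ if it is constant on both. These positive numbers may depend on the vertex. The weight of $d$ is the product of the vertex weights.

A \emph{sign sum} is a random function on the faces of the form $\sum_r\varepsilon_rg_r$. Here the sum is finite, the $g_r$ are fixed functions with values in $\{0,\pm1\}$, and the $\varepsilon_r$ are independent uniform signs.

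\begin{lemma}\label{signs}
If $\gamma\ge\max(\alpha,\beta)$ at every vertex, then the weighted measure on the labellings of $\Gamma$ is a finite nonnegative combination of laws of sign sums.
\end{lemma}
The proof is in appendix~\ref{appsigns}.

\subsection{Two copies of the 6-Vertex model}\label{two}
Let $H,H'$ be independent samples of the model of Theorem~\ref{half}, and put
\[
\Sigma=H+H',\qquad d=H-H' .
\]
We describe the law of $d$ given $\Sigma$.

On an edge of $\Z^2$ where the increment of $\Sigma$ is $0$ or $2$, that of $d$ is $0$. On an edge where the increment of $\Sigma$ is $1$, that of $d$ is $\pm1$. Let $\Gamma$ be the union of the dual edges crossing the edges of this second kind. It is finite. Around a unit square the parity of $\Sigma$ changes an even number of times, so every dual vertex has degree $0$, $2$ or $4$ in $\Gamma$. Forgetting the vertices of degree $2$, we may view $\Gamma$ as a diagram.

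The complement of $\Lambda$ is connected and $H=H'$ there, so it lies in a single face, which we take as the root. Then $d$ is a labelling. Conversely, for any labelling $d$, the functions $(\Sigma\pm d)/2$ equal $H_0$ outside $\Lambda$ and have increments in $\{0,1\}$. Thus the pairs $(H,H')$ with sum $\Sigma$ correspond bijectively to the labellings of $\Gamma$.

Now compare weights, one unit square at a time. At a dual vertex of degree $0$, the patterns of $H$ and $H'$ are determined by $\Sigma$. At a vertex of degree $2$ there are two possibilities for the increments of $d$. They are opposite to each other, so passing from one to the other exchanges the patterns of $H$ and $H'$. In both cases the product of the two weights does not depend on $d$.

At a vertex of degree $4$, all four increments of $H$ and $H'$ are complementary. Hence $H$ and $H'$ show the two patterns of one and the same type. Up to sign and an additive constant, the pattern of $d$ and the product of the weights are
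\[
\sq0112:\ a^2,\qquad \sq01{-1}0:\ b^2,\qquad \sq0110:\ c^2 .
\]
These are the weights of section~\ref{diagrams}, with $(\alpha,\beta,\gamma)=(a^2,b^2,c^2)$.

By Lemma~\ref{signs}, the law of $d$ given $\Sigma$ is a mixture of laws of sign sums. So is the law of $d-d(y)$, as we see by moving the root to the face containing $y$.

Let $X=\sum_pt_pH(p)$ and $\tau=\|t\|$, or else $X=H(x)-H(y)$ and $\tau=1$. Let $X'$ be the same function of $H'$. In both cases $X+X'$ is a function of $\Sigma$, and we have shown:
\begin{equation}\label{mix}
\text{given $\Sigma$, the law of $X-X'$ is a mixture of laws of sums }\sum_r\varepsilon_r\lambda_r\text{ with }|\lambda_r|\le\tau .
\end{equation}
In the second case, moreover, $\lambda_r\in\{0,\pm1\}$.

\subsection{Location of the zeros}
We prove Theorem~\ref{half}; we may assume $\tau>0$. For real $\rho$ and $\theta$, \eqref{mix} gives
\begin{equation}\label{key}
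\bigl|\E\,e^{(\rho+i\theta)X}\bigr|^2=\E\bigl[e^{\rho(X+X')}e^{i\theta(X-X')}\bigr]=\E\Bigl[e^{\rho(X+X')}\prod_r\cos(\theta\lambda_r)\Bigr],
\end{equation}
where the last expectation is over $\Sigma$ and the mixture. The right-hand side is strictly positive for $|\theta|<\pi/2\tau$. With $\tau=1$ and $w=e^{\rho+i\theta}$ this is (i). For $A_n(x;w)$, take $y=(0,0)$.

A real polynomial without zeros in the open right half-plane is a constant times a product of factors $w+p$ and $w^2+pw+q$ with $p,q\ge0$. Normalized to equal $1$ at $w=1$, each factor is the generating function of a variable $Y$ with values in $\{0,1,2\}$. This is the first assertion of (ii). Since $\E|Y-\E Y|^3\le2\Var Y$, the second follows from the Berry--Esseen inequality for independent summands, whose constant is less than $1$ \cite{vB}.

For (iii), the function $\Phi(z)=\log\E\,e^{zX}$ is analytic in the strip $|\operatorname{Im}z|<\pi/2\tau$ and real on the real axis. By \eqref{key}, $\operatorname{Re}\Phi(\rho+i\theta)$ is nonincreasing in $\theta\in[0,\pi/2\tau)$. Therefore $\operatorname{Im}\Phi'\ge0$ in the upper half of the strip. We finish with Rogosinski's argument \cite{Rog}. From $\Phi'(z)=\sum_{m\ge0}\kappa_{m+1}z^m/m!$ we get, for $m\ge1$,
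\[
\frac{\kappa_{m+1}}{m!\,\tau^m}=\frac2\pi\int_0^\pi\operatorname{Im}\Phi'(e^{i\phi}/\tau)\,\sin m\phi\,d\phi .
\]
As $|\sin m\phi|\le m\sin\phi$, the right-hand side is in absolute value at most $m$ times its value for $m=1$. Hence $|\kappa_{m+1}|\le m\cdot m!\,\tau^{m-1}\kappa_2$, which implies (iii).\qed

\smallskip
We also recover the log-concavity of $p_k=\PP(H(x)=k)$, known from \cite{Sh}. Let $l\ge k+2$. By \eqref{mix}, given $\Sigma$ with $\Sigma(x)=k+l$, the variable $d(x)$ is a simple random walk at an independent random time. It therefore equals $l-k-2$ at least as often as $l-k$, so that
\begin{equation}\label{logc}
p_k\,p_l\le p_{k+1}\,p_{l-1}.
\end{equation}
In particular $(p_k)$ is log-concave and has no internal zeros.

\subsection{Local limits of ASMs}
From now on $a=b=c$. Let $\nu_{n,x}$ be the law in $\Omega$ of $H(x+\cdot)$ for a uniform ASM of size $n$. By compactness, every sequence of sizes has a subsequence along which the measures $d\xi\,\nu_{n,\lfloor n\xi\rfloor}$ on $[0,1]^2\times\Omega$ converge weakly, to $d\xi\,\nu^\xi$ say. It is enough to establish \eqref{frozen} and \eqref{deloc} below along such a subsequence.

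For a continuous $F$ on $\Omega$ and a measurable $B\subset[0,1]^2$, approximating the indicator of $B$ in $L^1$ by continuous functions gives
\begin{equation}\label{stable}
\int_B\nu_{n,\lfloor n\xi\rfloor}(F)\,d\xi\longrightarrow\int_B\nu^\xi(F)\,d\xi .
\end{equation}
A unit translation of the configuration amounts to moving $\xi$ by $1/n$, so $\nu^\xi$ is a state for almost every $\xi$. Summation by parts against a smooth test function and (F2) give $S(\nu^\xi)=\nabla\hh(\xi)$ almost everywhere.

We claim that
\begin{equation}\label{local}
\nu^\xi=\nu_{\nabla\hh(\xi)}\qquad\text{for almost every }\xi\in\LL .
\end{equation}
The argument is the usual comparison of entropies. An ASM is determined by its increments at the points of $\{0,\dots,n-1\}^2$. Tile $\Z^2$ with $m\times m$ blocks; those inside this square cover all but $O(mn)$ of its points. By subadditivity of entropy, averaged over the $m^2$ translates of the tiling,
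\[
n^{-2}\log A_n\le m^{-2}\int\Ent_m(\nu_{n,\lfloor n\xi\rfloor})\,d\xi+O(m/n).
\]
The function $\Ent_m$ is concave and continuous. Apply Jensen's inequality on each square of a fine grid in $[0,1]^2$, let $n\to\infty$, refine the grid, and finally let $m\to\infty$. Using (F2) we find
\[
\int s(\nabla\hh(\xi))\,d\xi\le\int\ent(\nu^\xi)\,d\xi .
\]
The reverse inequality holds between the integrands, so $\ent(\nu^\xi)=s(\nabla\hh(\xi))$ almost everywhere.

Fix such a $\xi\in\LL$ and put $u=\nabla\hh(\xi)$. By concavity and (F1) there is an affine function $\psi\ge s$ on $[0,1]^2$ with equality only at $u$. Each ergodic component $\nu$ of $\nu^\xi$ satisfies
\[
\ent(\nu)\le s(S(\nu))\le\psi(S(\nu)).
\]
The two extreme terms both average to $s(u)$ over the components. Hence almost every component has slope $u$ and entropy $s(u)$, and \eqref{local} follows from (F3).

\subsection{The liquid region}\label{liquid}
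Let $p_R(k|H)$ be the probability that the height at the origin is $k$ after $H$ is resampled in $\Lambda_R$. The quantity
\[
C_R(H)=\sum_kp_R(k|H)^2
\]
depends on finitely many increments only, so it is a continuous function on $\Omega$.

\begin{lemma}\label{rough}
If $\nu$ is an ergodic, rough Gibbs state, then $\nu(C_R)\to0$ as $R\to\infty$.
\end{lemma}
This is a form of the dichotomy between smooth and rough states in \cite[Chapter 8]{Sh}. A proof is given in appendix~\ref{apprough}.

Suppose that $x+\Lambda_R\subset\{1,\dots,n-1\}^2$. Resampling in this box preserves the uniform measure on ASMs, so by Jensen's inequality
\[
\sum_k\PP(H(x)=k)^2\le\nu_{n,x}(C_R).
\]
By Chebyshev's inequality, $H(x)$ lies with probability at least $3/4$ in a set of at most $4\sigma_n(x)+1$ integers. The left-hand side is therefore at least $9/(64\sigma_n(x)+16)$. Combining this with \eqref{stable} and \eqref{local},
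\[
\limsup_{n\to\infty}\int_\LL\frac{9\,d\xi}{64\,\sigma_n(\lfloor n\xi\rfloor)+16}\le\int_\LL\nu_{\nabla\hh(\xi)}(C_R)\,d\xi .
\]
As $R\to\infty$ the right-hand side tends to $0$, by (F3), Lemma~\ref{rough} and dominated convergence. Thus
\begin{equation}\label{deloc}
\delta_n:=\int_\LL\frac{d\xi}{1+\sigma_n(\lfloor n\xi\rfloor)}\longrightarrow0 .
\end{equation}

Let $\LL_n$ be the set of $\xi\in\LL$ with $1+\sigma_n(\lfloor n\xi\rfloor)\ge\delta_n^{-1/2}$. By Markov's inequality, $\LL\setminus\LL_n$ has area at most $\delta_n^{1/2}$. Part (i) of Theorem~\ref{main} now follows from Theorem~\ref{half}(ii).

Log-concave distributions on $\Z$ without internal zeros, which are asymptotically Gaussian with variance tending to infinity, satisfy the local limit theorem uniformly in $k$ \cite[Lemma 2]{Bender}. By \eqref{logc} this applies along every sequence of points $\xi_n\in\LL_n$, which proves (ii).

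For (iii), take a linear combination $X$ of the normalized heights, with fixed coefficients. Its variance is bounded. As a combination of the heights themselves it has $\|t\|\to0$, so by Theorem~\ref{half}(iii) its cumulants of order at least $3$ tend to $0$. Along any subsequence on which the covariance matrix converges, the method of moments and the Cram\'er--Wold theorem give a jointly Gaussian limit.

\subsection{The frozen region}
At almost every $\xi\notin\LL$, the slope of $\nu^\xi$ is on the boundary of $[0,1]^2$. One of the two families of increments \eqref{incr} is then almost surely constant. To prove \eqref{frozen} we must show that the other family is constant too. It is here that integrability is used.

Fix $1\le i\le n-1$. A \emph{plateau} at level $i$ is a maximal integer interval $[j_1,j_2]$, with $j_2>j_1$, on which $H(i-1,\cdot)$ and $H(i+1,\cdot)$ are constant and differ by $1$. Its \emph{length} is $\ell=j_2-j_1$.

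\begin{lemma}\label{plateau}
For a uniform ASM of size $n$ and for every $i$,
\[
\E\sum(\ell^2-1)\le14\,n ,
\]
where the sum runs over the plateaus at level $i$.
\end{lemma}
The proof is in appendix~\ref{appplateau}.

By the lemma, the expected proportion of points of the square lying in a plateau of length at least $\ell$ is $O(1/\ell)$, uniformly in $n$. By \eqref{stable} and translation invariance, for almost every $\xi$ there is $\nu^\xi$-almost surely no infinite plateau.

Suppose that all increments in the variable $j$ vanish. Then $H$ depends on $i$ only, and two consecutive unequal increments in $i$ would create an infinite plateau. So, almost surely, $H$ is affine in this case. The other three cases follow from the symmetries of the uniform measure: reversing the order of the rows exchanges the values $0$ and $1$ of the increments in $j$, and transposition exchanges $i$ with $j$.

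Hence $\nu^\xi$ is carried by affine functions for almost every $\xi\notin\LL$, and \eqref{stable} yields \eqref{frozen}. This completes the proof of Theorem~\ref{main}.\qed

\subsection{Proof of the corollary}
The state $\nu_u$ is Gibbs and tail trivial. By backward martingale convergence, it is the weak limit of the models on $\Lambda_R$ with boundary condition $H_0$, for $\nu_u$-almost every $H_0$. For fixed $y$ the variable $H(y)-H(0)$ is bounded, so the inequality of Theorem~\ref{half}(ii) passes to the limit. If $y\notin\Lambda_R$, resampling in $\Lambda_R$ leaves $H(y)$ unchanged, and as in section~\ref{liquid}
\[
\sum_k\nu_u\bigl(H(0)-H(y)=k\bigr)^2\le\nu_u(C_R).
\]
By Lemma~\ref{rough}, the variance of $H(y)-H(0)$ tends to infinity with $|y|$.\qed

\appendix

\section{Labellings and sign sums}\label{appsigns}
We prove Lemma~\ref{signs} in a stronger form, which is suited to induction. On a face adjacent to the root, a labelling takes the value $\pm1$. Call \emph{constraint} a condition
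\[
d(f)=d(f')\qquad\text{or}\qquad d(f)=-d(f'),
\]
where $f$ and $f'$ are faces adjacent to the root, possibly equal. We claim that \emph{the weighted measure on the labellings satisfying any given set of constraints is a nonnegative combination of laws of sign sums}. The zero measure counts as the empty combination.

The induction is on the number of vertices and, for a given number of vertices, on the number of components. For the empty diagram, $d=0$ is a sign sum.

\subsection{The root has a corner}
Suppose that the root has a corner at a vertex $v$. Let $f_0,f_1,f_2,f_3$ be the faces around $v$ in cyclic order, with $f_0$ the root. They need not be distinct. Put $d_k=d(f_k)$, so that $d_0=0$ and $d_1,d_3=\pm1$. Name the weights so that $\alpha$ corresponds to $d_0\ne d_2$ and $\beta$ to $d_1\neq d_3$. Checking the three cases, we see that the weight of $v$ equals
\begin{equation}\label{split}
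\alpha\,\mathbf 1_{d_1=d_3}+(\gamma-\alpha)\,\mathbf 1_{d_0=d_2}\mathbf 1_{d_1=d_3}+\beta\,\mathbf 1_{d_0=d_2}\mathbf 1_{d_1=-d_3}.
\end{equation}
All three coefficients are nonnegative.

There are two ways to replace $v$ with a pair of disjoint arcs. Let $\Gamma'$ be the diagram in which corners $1$ and $3$ are joined, and $\Gamma''$ the one in which corners $0$ and $2$ are joined. Root each at the face containing $f_0$. The labellings of $\Gamma'$ are exactly those of $\Gamma$ with $d_1=d_3$, and the labellings of $\Gamma''$ are those with $d_0=d_2$. The weights of the other vertices are unchanged. Faces adjacent to the root remain so, and the given constraints are therefore constraints for $\Gamma'$ and $\Gamma''$.

The first term of \eqref{split} is thus a multiple of a constrained measure on $\Gamma'$. The other two are multiples of constrained measures on $\Gamma''$, with one further constraint $d(f_1)=\pm d(f_3)$. The induction hypothesis applies to all three. A sign sum on $\Gamma'$ or $\Gamma''$ is a sign sum on $\Gamma$, so the claim follows in this case.

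\subsection{The root has no corner}
Now every component of $\Gamma$ that meets the boundary of the root is a simple closed curve. The complement of the root is then a union of disjoint closed discs $D_1,\dots,D_q$. Let $o_k$ be the face inside $D_k$ that runs along its boundary. These are all the faces adjacent to the root. Let $\Gamma_k$ be the part of $\Gamma$ in the interior of $D_k$, rooted at the face containing $o_k$.

Each labelling of $\Gamma$ is uniquely of the form
\[
d=\sum_{k=1}^q\eta_k\mathbf 1_{D_k}+\sum_{k=1}^qd^{(k)},
\]
where $\eta_k=d(o_k)=\pm1$ and $d^{(k)}$ is a labelling of $\Gamma_k$. The weight of $d$ is the product of the weights of the $d^{(k)}$, and the constraints involve $\eta$ only. If the constraints have no solution there is nothing to prove. Otherwise, after normalization, $\eta,d^{(1)},\dots,d^{(q)}$ are independent and $\eta$ is uniform among the solutions.

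Consider the graph on $\{1,\dots,q\}$ whose edges are the constraints, and fix one solution $\eta^0$. All solutions are obtained from $\eta^0$ by choosing a sign for each connected component $K$ of this graph. Hence
\[
\sum_k\eta_k\mathbf 1_{D_k}=\sum_K\varepsilon_Kg_K,\qquad g_K=\sum_{k\in K}\eta^0_k\mathbf 1_{D_k},
\]
with independent uniform signs $\varepsilon_K$. The discs are disjoint, so $g_K$ takes values in $\{0,\pm1\}$ and this is a sign sum.

Each $\Gamma_k$ has no more vertices than $\Gamma$ and has fewer components. By induction the law of $d^{(k)}$ is a mixture of laws of sign sums. A sum of independent sign sums is a sign sum, and the claim follows.\qed

\section{Rough states}\label{apprough}
We prove Lemma~\ref{rough}. Identify the set of height functions with $\Omega\times\Z$, the second coordinate being $H(y)$ for some $y$. Let $\tilde\nu$ be the product of $\nu$ with the counting measure. This $\sigma$-finite measure does not depend on $y$. Choosing $y\notin\Lambda_R$, we see that it is invariant under resampling in $\Lambda_R$.

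Averaging over this resampling is therefore the orthogonal projection of $L^2(\tilde\nu)$ onto the functions of the heights outside $\Lambda_R$. It sends $\mathbf 1_{H(0)=0}$ to $p_R(0|\cdot)$. These projections decrease with $R$, so $p_R(0|\cdot)$ converges in $L^2(\tilde\nu)$ to a function $p$. Since $p_R(k|H)=p_R(0|H-k)$,
\[
\nu(C_R)=\|p_R(0|\cdot)\|^2\longrightarrow\|p\|^2 .
\]

Suppose that $\|p\|>0$. Define $p$ everywhere as the lower limit of $p_R(0|\cdot)$ along a subsequence converging almost everywhere. Then $p(H)$ is unaffected by changing finitely many heights, and $\sum_kp(H-k)\le1$ by Fatou's lemma. The set $G\subset\Omega$ on which this sum is nonzero has $\nu(G)>0$.

Fix an enumeration of $\Z^2$. By ergodicity, almost every $H$ has a translate $H(y+\cdot)$ whose class lies in $G$. Take the first such $y$, and let $\chi(H)$ be the smallest integer $k$ that maximizes $p(H(y+\cdot)-k)$. Then $\chi(H+1)=\chi(H)+1$, and $\chi$ is unaffected by changing finitely many heights. The restriction of $\tilde\nu$ to $\{\chi=0\}$ is consequently a Gibbs probability measure on height functions whose image in $\Omega$ is $\nu$. This contradicts roughness.\qed

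\section{A sum rule from the refined enumeration}\label{appplateau}
We prove Lemma~\ref{plateau}. Row $i$ of the matrix consists of the $n$ unit squares between levels $i-1$ and $i$. Let $N_i^a$ and $N_i^b$ be the numbers of those of types $a$ and $b$, and put $W_i=N_i^a-N_i^b$. We estimate $\E W_i^2$ from above and from below.

\subsection{Upper bound}
Give the squares of row $i$ the weights
\[
a=\frac{\sin(\pi/3+t)}{\sin(\pi/3)},\qquad b=\frac{\sin(\pi/3-t)}{\sin(\pi/3)},\qquad c=1,
\]
and all other squares the weight $1$. This amounts to changing the spectral parameter of one row. By the Yang--Baxter equation the partition function is symmetric in the spectral parameters of the rows (see \cite[Appendix B]{FZJ}), so it does not depend on $i$.

We have $\log a=t/\sqrt3-2t^2/3+O(t^3)$, and $\log b$ is obtained by changing the sign of $t$. Extracting the coefficient of $t^2$, we find that
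\[
\E W_i^2-4\,\E(N_i^a+N_i^b)
\]
does not depend on $i$. Every row has a nonzero entry, so $N_i^a+N_i^b\le n-1$, with equality for $i=1$. Hence $\E W_i^2\le\E W_1^2$.

If the $1$ of the first row is in column $k$, then $W_1=2k-n-1$. By the refined enumeration \cite{Zeil}, this has probability
\[
\binom{n+k-2}{n-1}\binom{2n-k-1}{n-1}\bigg/\binom{3n-2}{2n-1}.
\]
That is, $k-1$ is beta-binomial with $n-1$ trials and parameters $(n,n)$. The variance of this law gives
\begin{equation}\label{upper}
\E W_i^2\le\E W_1^2=\frac{(n-1)(3n-1)}{2n+1}\le\frac{3n}2 .
\end{equation}

\subsection{Lower bound}
Write $H_\pm=H(i\pm1,\cdot)$ and $V=H(i,\cdot)$, and condition on all heights except those of $V$. The plateaus at level $i$ are then fixed. They lie in $[1,n-1]$, because $H_+-H_-$ equals $0$ for $j\le0$ and $2$ for $j\ge n$.

Consider a plateau $[j_1,j_2]$ of length $\ell$, on which $H_-=h$ and $H_+=h+1$. There $V$ is one of the $\ell+2$ nondecreasing sequences with values in $\{h,h+1\}$. Say that $V$ \emph{jumps} on the plateau if $V(j_1)=h$ and $V(j_2)=h+1$.

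The $\ell$ sequences which jump are admissible whatever the other values of $V$. Indeed, by maximality at least one of $H_\pm$ increases between $j_1-1$ and $j_1$, which forces $V(j_1-1)\in\{h-1,h\}$. In the same way $V(j_2+1)\in\{h+1,h+2\}$. So $V$ jumps with probability at least $\ell/(\ell+2)\ge1/3$.

Now condition also on the values of $V$ outside the interiors of the plateaus. On the plateaus where $V$ jumps, the positions of the jumps are independent, each uniform among $\ell$ consecutive values. Along such a plateau, the squares of row $i$ have type $a$ to the left of the jump and type $b$ to its right. Thus $W_i$ is a constant plus twice the sum of these positions. Its conditional variance is $\sum(\ell^2-1)/3$, summed over the plateaus where $V$ jumps. Therefore
\[
\E W_i^2\ge\frac19\,\E\sum(\ell^2-1),
\]
the sum now running over all plateaus at level $i$. Together with \eqref{upper}, this proves the lemma.\qed

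\end{document}
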